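\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\ep}{\hfill$\Box$\medskip}

\title[Onset of oscillations of a massive piston]{Fluctuations of a massive piston in an ideal gas and the onset of its oscillations}
\author{Claude}
\date{Autonomous unpublished manuscript}

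\begin{document}

\begin{abstract}
Chernov and Lebowitz predicted that a massive piston in a cube of side $L$, filled with an ideal gas with a double-peaked velocity distribution, starts to oscillate macroscopically at a time of order $L\log L$. We prove this for the Newtonian dynamics when the gas consists of two sufficiently cold Gaussian streams. The piston has Gaussian fluctuations, which grow along the most unstable modes of the hydrodynamic equations. It is first displaced by a small fixed fraction of $L$ at time $\frac{3}{4\lambda}L\log L+O(L)$, where $\lambda$ is the growth rate of these modes. The proof controls of order $\log L$ recollisions per particle and needs no velocity cutoff.
\end{abstract}

\maketitle

\section{Introduction}

The adiabatic piston is one of the simplest mechanical systems in which a macroscopic observable is driven by many microscopic ones. A wall of mass $M\sim L^2$ slides in a cube of side $L$ and collides elastically with $N\sim L^3$ non-interacting particles. \textsc{Lebowitz}, \textsc{Piasecki} and \textsc{Sinai} \cite{LPS} proposed hydrodynamic equations for this system on the time scale $L$. \textsc{Chernov}, \textsc{Lebowitz} and \textsc{Sinai} \cite{CLS1}, \cite{CLS2} derived them, for initial speeds bounded away from $0$ and $\infty$, on a time interval in which no particle hits the piston more than twice.

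If the gas is uniform and has an even velocity distribution, the hydrodynamic equations keep the piston at rest forever. For a double-peaked distribution, however, \textsc{Chernov} and \textsc{Lebowitz} \cite{CL} observed macroscopic oscillations in simulations. They predicted an onset time of order $L\log L$ and attributed it to an instability of the hydrodynamic equations. \textsc{Caglioti}, \textsc{Chernov} and \textsc{Lebowitz} \cite{CCL} found linearly unstable equilibria and gave evidence, but no proof, that the mechanical system behaves like a randomly perturbed solution. To our knowledge, the prediction has not been proved for any velocity distribution. The obstacle is that the fluctuations must be followed to precision $o(N^{-1/2})$ at first, and then through an unbounded number of recollisions. We do this for two cold Gaussian streams.

After rescaling, the particles have unit mass and move in $[-1,1]$, with elastic reflection at $\pm1$. The piston has position $Y$ and velocity $V$. With $\eps=2/(M+1)$, a collision with a particle of velocity $v$ results in
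\[
V'=(1-\eps)V+\eps v,\qquad v'=-(1-\eps)v+(2-\eps)V.
\]
This is a billiard in a polytope. It is defined for almost all initial data and preserves the energy and the Lebesgue measure (see \cite[Chapter 6]{CFS}).

\begin{assumption}\label{asmp}
\begin{enumerate}[(a)]
\item The ratio $M/N^{2/3}$ has a limit in $(0,\infty)$ as $N\to\infty$.
\item The particles initially form a Poisson process of intensity $Np(v)\dd x\dd v$ on $(-1,1)\times\rr$, where
\[
p(v)=c_\beta\,e^{-\beta(|v|-1)^2/2},\qquad \int_0^\infty p(v)\dd v=1.
\]
The parameter $\beta$ is fixed and exceeds a sufficiently large absolute constant.
\item $(Y(0),V(0))$ is independent of the gas and uniform on $[-N^{-2},N^{-2}]^2$.
\end{enumerate}
\end{assumption}

The growing modes of the linearized hydrodynamic equations correspond to the zeros of
\begin{equation}\label{disp}
\Delta(z)=\int_0^\infty\Big(vp(v)-\frac{v^2p'(v)}{e^{2z/v}-1}\Big)\dd v,\qquad \re z>0.
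\end{equation}
Up to normalization, this is the dispersion relation \cite[(4.9)]{CCL}.

\begin{proposition}\label{spec}
Under Assumption \ref{asmp}, the zeros of $\Delta$ have a maximal real part $\lambda=\frac14\log\beta+O(1)$. It is attained at finitely many zeros $z_j=\lambda+i\omega_j$, all of which are simple and non-real.
\end{proposition}

These modes are excited by the net force $\Pi$ that the same gas would exert on a piston clamped at $0$. If $t_{i,0}<t_{i,1}<\cdots$ are the times at which particle $i$ would hit such a piston, we set
\[
\Pi=-\frac2N\sum_i\operatorname{sgn}(x_i(0))\,|v_i(0)|\sum_{k\ge0}\delta_{t_{i,k}},
\qquad g^N_j=\frac{\sqrt N\,\widehat\Pi(z_j)}{8z_j\Delta'(z_j)},
\]
where the hat denotes the Laplace transform. By the central limit theorem for Poisson integrals, for bounded continuous $f$ of exponential decay, $\sqrt N\int f\dd\Pi$ is asymptotically centered normal with variance
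\begin{equation}\label{var}
8\int_0^\infty\!\int_{-1}^1\Big|\sum_{k\ge0}f\Big(\frac{2k+1-\xi}{v}\Big)\Big|^2v^2p(v)\dd\xi\dd v.
\end{equation}
In particular, $g^N=(g^N_j)_j$ converges in law to a centered Gaussian vector that is almost surely non-zero. We put $Y=0$ at negative times and define, for $\psi\in C_c^\infty((0,\infty))$,
\[
F_\psi(t)=\frac1{2\pi i}\int_{\re z=\lambda+1}\frac{\widehat\psi(z)\,e^{zt}}{8z\Delta(z)}\dd z.
\]
Our first result describes the fluctuations of the piston, and the second its hitting times.

\begin{theorem}\label{thm1}
Let Assumption \ref{asmp} hold.
\begin{enumerate}[(a)]
\item For $\psi\in C_c^\infty((0,\infty))$ and $t\ge0$, we have $\sqrt N(\psi*Y-F_\psi*\Pi)(t)\to0$ in probability. Hence the finite-dimensional distributions of $\sqrt N\,\psi*Y$ converge to those of a centered Gaussian process, with covariance determined by \eqref{var}.
\item Suppose that $\alpha_N=N^{-1/2}e^{\lambda t_N}$ satisfies $N^{-1/30}\le\alpha_N\to0$. Then
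\[
\frac{Y(t_N+s)}{\alpha_N}-\sum_jg^N_j\,e^{i\omega_jt_N}e^{z_js}\longrightarrow0
\]
in probability, locally uniformly in $s\in\rr$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm2}
Let Assumption \ref{asmp} hold and set $\tau_\delta=\inf\{t\ge0:|Y(t)|\ge\delta\}$. There are $\delta_0>0$ and $C_0<\infty$ such that, for every $\delta\in(0,\delta_0]$,
\[
\lim_{N\to\infty}\pp\bigg(\Big|\lambda\tau_\delta-\log\frac{\delta\sqrt N}{|g^N|}\Big|\le C_0\bigg)=1.
\]
In particular, $\tau_\delta-\frac1{2\lambda}\log N$ is bounded in probability.
\end{theorem}

\begin{rmk}
In the cube of \cite{CL} one has $N=L^3/2$, and our unit of time is $L/2$. The onset therefore occurs at the physical time $\frac3{4\lambda}L\log L+O_{\pp}(L)$. The displacement is seeded by fluctuations of size $N^{-1/2}$, and not by the much larger thermal velocity $M^{-1/2}$ of the piston.
\end{rmk}

\begin{rmk}
We do not treat all linearly unstable distributions. In particular, the rectangular distribution simulated in \cite{CL} is not covered. The proof needs a strong instability and a positive density. Assumption \ref{asmp}(c) replaces the initial state $(0,0)$ of \cite{CL} so that the law of the system has a density.
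\end{rmk}

In Section \ref{sec2}, we derive from Liouville's theorem a pathwise inequality for the flux of particles onto the piston. Section \ref{sec3} contains the proof of Theorem \ref{thm1}, and Section \ref{sec4} that of Theorem \ref{thm2}. The main difficulty is the rough part of $V$. It starts at size $N^{-1/3}$, so it must be shown to grow at a rate below $2\lambda/3$. We achieve this by following the particles through two successive collisions: rough perturbations need almost two round trips to gain the factor $\sqrt\beta$ that the unstable modes gain in one.

Several ingredients have precedents. The flux inequality is a pathwise form of the relative entropy method \cite{Ya}, and entropy bounds of order $o(\sqrt N)$ are used to identify fluctuations in \cite{JM}. The Poisson structure of first collisions underlies \cite{Ho} and \cite{DGL}. The final bootstrap follows the usual route from linear to non-linear instability \cite{GS}; see \cite{HN} for logarithmic times in mean-field particle systems. Hitting times of non-Markovian observables are obtained from a Gaussian linearization, on bounded time intervals, in \cite{ASZ}.

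\section{Preliminaries}\label{sec2}

The constants $c,C>0$ are absolute. Constants $C_\beta$ may depend on the parameters in Assumption \ref{asmp}. We write $o(1)$ for deterministic quantities tending to $0$ as $N\to\infty$ with these parameters fixed.

\subsection{The linear problem}\leavevmode

\pf{Proof of Proposition \ref{spec}.} Write $\Delta(z)=m+\sum_{k\ge1}K(kz)$, where $m=\int_0^\infty vp\dd v$ and
\[
K(z)=-\int_0^\infty v^2p'(v)e^{-2z/v}\dd v=\int_0^\infty(2v+2z)e^{-2z/v}p(v)\dd v.
\]
Thus $\Delta>0$ on $(0,\infty)$. By the Riemann--Lebesgue lemma, $\Delta\to m$ as $|z|\to\infty$ in $\re z\ge1$, so this half-plane contains finitely many zeros.

Let $h=\beta^{-1/2}\to0$, so that $m\to1$, and let $a_0=\frac14\log\beta-1$. Since $1/v\ge2-v$,
\[
\int_0^\infty(1+v)^3|v-1|^l\,|p'(v)|\,e^{-2ka_0/v}\dd v=O(h^{k-1+l}),\qquad k\in\{1,2\},\ l\in\{0,1\}.
\]
On $\re z\ge a_0$, it follows that $K'+2K$, the sum $\sum_{k\ge2}K(kz)$ and the derivative of this sum are all $O(h)$. Hence $\Delta'=2m+O(h)$ at every zero there, and these zeros are simple. The same bounds exclude zeros with $\re z\ge a_0+C$.

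Choose $\omega\in[1/h,1/h+\pi]$ with $ie^{-2i\omega}=-1$, and let $z_0=\frac12\log(2\omega)-1+i\omega$. The substitution $v=1+h\xi$ and dominated convergence give $e^{2z}K(z)/(2z)\to e^{-2}$, uniformly for $|z-z_0|\le1$. So $\Delta(z_0+z)\to1-e^{-2z}$ on the unit disc, and Hurwitz's theorem gives a zero at vanishing distance from $z_0$. Its real part exceeds $a_0$. \ep

Fix $\lambda'$ with $\max(\lambda/1.05,\,0.24\log\beta)<\lambda'<\lambda$ such that no zero has real part in $[\lambda',\lambda)$. Moving the contour shows that $F_\psi$ vanishes on $(-\infty,0]$ and equals the sum of the residues at the $z_j$, up to a function whose derivatives of each order are $O(e^{\lambda't})$ on $\rr$. An integration by parts gives
\begin{equation}\label{modes}
\Big|\sqrt N\,F_\psi*\Pi(t)-\sum_j\widehat\psi(z_j)g^N_je^{z_jt}\Big|\le C_{\beta,\psi}\,\Theta_Ne^{\lambda't},
\end{equation}
where $\Theta_N=\sqrt N\int_0^\infty e^{-\lambda's}|\Pi([0,s])|\dd s$. These variables are tight, because $N\,\E\,\Pi([0,s])^2\le C(1+s)^2$. Finally, define
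\[
\mathcal Lf(s)=8\int_0^\infty\Big(vp(v)f'(s)-v^2p'(v)\sum_{k\ge1}f'(s+2k/v)\Big)\dd v.
\]
This operator multiplies $e^{-zs}$ by $-8z\Delta(z)$, so
\begin{equation}\label{inverse}
\mathcal L\big(F_\psi(T-\cdot)\big)=-\psi(T-\cdot).
\end{equation}

\subsection{Collisions and shadows}

Let $\sigma=1$ on the left of the piston and $\sigma=-1$ on its right. The piston is at distance $1+\sigma Y$ from the wall on side $\sigma$. From now on $v>0$ denotes a speed, and
\begin{gather*}
\bar v=1+v,\qquad I=[0.99,1.01],\qquad \varphi(x)=\min(x^2,|x|),\\
\tr x=\max(-2,\min(x,2)),\qquad U=\tr V,\qquad Y^*(t)=\sup_{s\le t}|Y(s)|.
\end{gather*}

The reflections at the wall cut the path of a particle into \emph{excursions}. The first piston collision of an excursion is called \emph{primary}, unless the excursion starts at time $0$ in the direction of the wall. All other piston collisions are \emph{secondary}. Before a primary collision, the distance of the particle from its wall is $vs-q$ for a constant $q$, its \emph{label}. The collision occurs when $q_{\sigma,v}(s)=vs-1-\sigma Y(s)$ first reaches $q$. Define
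\[
Z_{\sigma,v}(s)=\max_{[0,s]}q_{\sigma,v},\qquad w_{\sigma,v}=v-Z_{\sigma,v}',\qquad
A(t)=\sum_\sigma\int_0^t\varphi(w_{\sigma,1})\dd s.
\]
Let $n_{\sigma,v}=Z_{\sigma,v}-q_{\sigma,v}\ge0$. In the \emph{shadow} $\mathcal S_{\sigma,v}=\{n_{\sigma,v}>0\}$ we have $w_{\sigma,v}=v$. Almost everywhere else, $w_{\sigma,v}=\sigma V\le v$. Moreover,
\begin{equation}\label{incr}
\sigma\big(Y(s_2)-Y(s_1)\big)=\int_{s_1}^{s_2}w_{\sigma,v}\dd s+n_{\sigma,v}(s_2)-n_{\sigma,v}(s_1).
\end{equation}
A time $s$ is \emph{$\kappa$-calm in $[0,t]$} if $|Y(s')-Y(s)|\le\kappa|s'-s|$ for all $s'\in[0,t]$.

\begin{lemma}\label{geo}
\begin{enumerate}[(a)]
\item We have $\int_0^t\varphi(w_{\sigma,v})\dd s\le C\bar vA(t)$ for all $v>0$. For $v\in I$, also $A(t)\le C\sum_\sigma\int_0^t\varphi(w_{\sigma,v})\dd s$.
\item We have $\int_0^tU^2\dd s+|Y(t)-Y(0)-\int_0^tU\dd s|\le CA(t)$.
\item For $\kappa\in(0,1)$, the times that are not $\kappa$-calm in $[0,t]$ have measure at most $C\kappa^{-2}A(t)$.
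\end{enumerate}
\end{lemma}

\noindent\textbf{Proof.} (a) Fix $\sigma$, restrict all sets to $[0,t]$, and let $v<v'$. Then $\mathcal S_{v'}\subseteq\mathcal S_v$, and $w_v=w_{v'}$ off $\mathcal S_v$. On a component of $\mathcal S_v$ of length $l$, the function $Z_{v'}$ increases by at most $(v'-v)l$. Hence
\[
v|\mathcal S_v|\le\int_{\mathcal S_v}w_{v'}\dd s,\qquad\int_{\mathcal S_v}|w_{v'}|\dd s\le2v'|\mathcal S_v|.
\]
By Jensen's inequality and $w_{v'}\le v'$, the first bound gives $\int\varphi(w_v)\le(1+v')\int\varphi(w_{v'})$. For $v\ge1/2$, the second gives $\int\varphi(w_{v'})\le8v'\int\varphi(w_v)$. Now take one of the two speeds equal to $1$.

(b) Almost everywhere, $U^2\le4\varphi(w_{\sigma,1})$ and $|w_{\sigma,1}-\sigma U|\le3\varphi(w_{\sigma,1})$. Summing \eqref{incr} over $\sigma$ therefore gives $\sum_\sigma n_{\sigma,1}(t)\le3A(t)$. Insert this back into \eqref{incr}.

(c) Suppose that $s$ lies in neither of the shadows $\mathcal S_{\pm1,1}$, and that $|w_{\pm1,1}|$ have averages at most $\kappa$ on all subintervals of $[0,t]$ with endpoint $s$. Then \eqref{incr}, used for both signs, shows that $s$ is $\kappa$-calm. The two shadows have measure at most $A(t)$. By the Hardy--Littlewood maximal inequality, the condition on averages fails on a set of measure at most $C\kappa^{-1}\sum_\sigma\int_0^t|w_{\sigma,1}|\one_{\{|w_{\sigma,1}|>\kappa/2\}}\dd s\le C\kappa^{-2}A(t)$. \ep

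Since $Z_{\sigma,v}'\le\bar v+\varphi(w_{\sigma,v})$, every function $0\le k\le C$ satisfies
\begin{equation}\label{dZ}
\int_0^tk\dd Z_{\sigma,v}\le C\bar v\Big(\int_0^tk\dd s+A(t)\Big),\qquad
\int_0^tk|w_{\sigma,v}|\dd s\le\int_0^tk^2\dd s+C\bar vA(t).
\end{equation}

\subsection{A pathwise flux inequality}

A \emph{test function} is a Borel function $a(s,\sigma,v,Y,V)$ with $\sup(|a|-\beta\bar v/100)<\infty$. Let $N[a]_t$ be the sum of $a$ over the primary collisions in $[0,t]$, evaluated at the incoming velocities, and let
\[
\av a_t=\sum_\sigma\int_0^\infty p(v)\int_0^ta(s,\sigma,v,Y(s),V(s))\dd Z_{\sigma,v}(s)\dd v.
\]
Put $\iota=N^{-0.63}$, $\zeta=\min(\log N,\tau_{10^{-4}})$, and
\[
S(t)=\frac1N\sum_i\big(|v_i(0)|-|v_i(t)|\big),\qquad H(t)=\iota+\int_0^{t\vee0}S_+(s)\dd s.
\]
Let $\mathbb T$ be any deterministic translate of $\lceil N\rceil^{-2}\mathbb Z$, intersected with $[0,\log N]$.

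\begin{proposition}\label{flux}
Let $\mathcal A$ be a deterministic family of test functions with $\log|\mathcal A|\le N^{0.36}$. With probability tending to $1$, the following statements hold.
\begin{enumerate}[(a)]
\item For all $a\in\mathcal A$ and $t\le\zeta$,
\begin{equation}\label{fl}
[a]_t\le\av{a+10\bar va^2e^{10\bar v|a|}}_t+2\beta H(t).
\end{equation}
If $a$ vanishes for $v>1.05$, then $H(t)$ may be replaced by $H(t-1.7)$.
\item $S\ge-\iota$ on $[0,\log N]$.
\item For $T\in\mathbb T$, $d\in[0,1]$ and integers $1\le R\le N$,
\begin{align*}
N^{-1}\#\{i:|x_i(T)|\le d\}&\le Cd+\beta S_+(T)+\iota,\\
N^{-1}\textstyle\sum_iv_i(0)^2\one_{\{|v_i(0)|>R\}}&\le Ce^{-R}+\iota.
\end{align*}
No particle starts in $[-N^{-2},N^{-2}]$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof.} Let $\nu$ be the product of the Poisson law of the gas and the measure $e^{-\beta MV^2/2}\dd Y\dd V$ on $(-1,1)\times\rr$. For large $N$, it has mass at most $1$, and the initial law is at most $N^4\nu$. For a given number of particles, the density of $\nu$ is a function of the energy times $e^{\beta\sum|v_i|}$. By Liouville's theorem, the flow therefore maps $e^{-\beta NS(t)}\nu$ to $\nu$. Writing $\mathbf x(t)$ for the state of the system, we get
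\begin{equation}\label{liou}
\E\,e^{F(\mathbf x(t))-\beta NS(t)}\le N^4\int e^F\dd\nu.
\end{equation}
If $\mathcal F$ is a finite family of functions with $\int e^F\dd\nu\le2$, Jensen's inequality gives
\begin{equation}\label{ent}
\E\Big(\max_{F\in\mathcal F}F(\mathbf x(t))-\beta NS(t)\Big)_+\le\log(1+2N^4|\mathcal F|).
\end{equation}

(a) Start the dynamics from $\nu$ at a time $t_0$, and stop it at time $\log N$ or when $|Y|\ge10^{-4}$. Reveal each particle when it first hits the piston. Between two such times, the revealed data determine the path of the piston, and hence the set of initial points whose free trajectories it has met. The unrevealed particles remain Poisson outside this set, by the spatial Markov property at stopping sets \cite[Theorem A.3]{LPY}. In the variables $(\sigma,q,v)$, the particles have intensity $Np(v)\dd q\dd v$. The first collisions that are primary thus have compensator $Np(v)\dd Z_{\sigma,v}\dd v$, with the running maximum started at $t_0$.

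Select the particles that at time $t_0$ move towards their wall at a distance between $0.8$ and $0.9$ from it. Their next piston collision is primary, with label in $vt_0+(0.8,0.9)$. Let $\mathcal M_{t_0}(t)$ be the sum of $10va$ over these collisions up to time $t$, minus the integral of $e^{10va}-1$ against their compensator. Then $e^{\mathcal M_{t_0}}$ is a non-negative local martingale. By Doob's inequality, $F=\frac12\sup_t\mathcal M_{t_0}(t)$ satisfies $\int e^F\dd\nu\le2$, and $F$ is a function of the state at time $t_0$.

A primary collision with label $q$ is selected for a set of times $t_0\ge0$ of length $\vartheta(q)/(10v)$, where $\vartheta(q)=\min(1,10(q-0.8)_+)$. To supply the missing weight, define $\mathcal M'$ in the same way from time $0$, using $(1-\vartheta(q))a$ and the labels $q<0.9$. By \eqref{ent} and Markov's inequality, with probability tending to $1$,
\[
\max_a\sup_t\mathcal M'(t)+\int_0^{\log N}\Big(\max_a\sup_t\mathcal M_{t_0}(t)-2\beta NS(t_0)\Big)_+\dd t_0\le N\iota.
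\]
Before $\zeta$, restarting the running maximum at $t_0$ does not affect the selected labels. So, for $t\le\zeta$, Fubini's theorem gives
\[
\frac1N\Big(\mathcal M'(t)+\int_0^t\mathcal M_{t_0}(t)\dd t_0\Big)
=[a]_t-\Big\langle\vartheta\,\frac{e^{10va}-1}{10v}+e^{(1-\vartheta)a}-1\Big\rangle_t.
\]
Now \eqref{fl} follows from $e^x-1\le x+x^2e^{|x|}$. A selected particle of speed at most $1.05$ needs time at least $1.79/1.05>1.7$ to reach the piston. For such speeds only $t_0\le t-1.7$ contribute.

(b) The $\nu$-measure of the states with a piston collision within time $h$ is at most $CNh$. Apply \eqref{liou} to this event, sum over a grid of mesh $h$, and let $h\to0$. By Fatou's lemma, the sum of $e^{-\beta NS(s-)}$ over the collision times $s\le\log N$ has expectation at most $CN^5\log N$. Also, $\E e^{-\beta NS(\log N)}\le N^4$. Since $S$ is constant between collisions, Markov's inequality gives (b).

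(c) Apply \eqref{liou} to $F=\sum_if(x_i,v_i)-N\iint(e^f-1)p$, with $f=\one_{\{|x|\le d\}}$, $d\in N^{-1}\mathbb N$, or with $f=v^2\one_{\{|v|>R\}}$. Markov's inequality and a union bound give the two estimates. The last assertion fails with probability $O(1/N)$. \ep

Let $\eta=1/100$. Each test function used below is specified by $O(N^{1/3+2\eta}\log N)$ parameters, each ranging over a deterministic set of polynomial size. We place all of them, with their negatives and the multiples that we use, in $\mathcal A$, and work on the event of Proposition \ref{flux}. The parameters may then be chosen depending on the whole trajectory.

Suppose that $|a|\le C\bar vk(s)$ along the trajectory, with $0\le k\le4$. Then \eqref{fl} and \eqref{dZ} give
\begin{equation}\label{fl1}
|[a]_t-\av a_t|\le C\Big(\int_0^tk^2\dd s+A(t)+\beta H(t)\Big).
\end{equation}
If $a$ also vanishes for $v\in I$, we can apply \eqref{fl} to $\pm c\beta a$, because $(v-1)^2\ge c\bar v^2$ off $I$. This gives
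\begin{equation}\label{fl2}
|[a]_t-\av a_t|\le Ce^{-c\beta}\Big(\int_0^tk^2\dd s+A(t)\Big)+CH(t).
\end{equation}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

At a primary collision, put $u=\sigma V+\frac\eps2(v-\sigma V)$. The particle leaves with velocity $v-2u$ towards its wall, and the piston gains momentum $2\sigma(v-u)$. Let $ND_{\rm s}(t)$ be the total absolute momentum exchanged in secondary collisions up to time $t$. We measure the size of the perturbation by
\[
Q(t)=\iota+\sup_{s\le t}S_+(s)+A(t)+D(t),\qquad D(t)=D_{\rm s}(t)+2\big[\,|u-\sigma U|\,\big]_t,
\]
with $Q=0$ at negative times. An \emph{envelope} is a function
\[
b(t)=N^{-1/2}(k_1e^{\lambda t}+k_2e^{\lambda't}),\qquad k_1\ge0,\ k_2\ge1.
\]
The theorem rests on two estimates, whose constants do not depend on the envelope.

\begin{proposition}\label{apriori}
There are a probability density $\chi\in C_c^\infty((0,1))$ and $\delta_1\in(0,1/2)$ with the following property. If $t\le\zeta$, $b(t)\le\delta_1$, and $\max(|\chi*Y|,A)\le b$ on $[0,t]$, then
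\begin{equation}\label{Qb}
Q+(Y^*)^2\le C_\beta\big(b^2+N^{-0.03}b^{1.2}\big)\quad\text{on }[0,t].
\end{equation}
\end{proposition}

\begin{proposition}\label{lin}
Fix $\psi\in C_c^\infty((0,\infty))$. If $t\le\zeta$, $b(t)\le1/2$ and \eqref{Qb} holds, then
\[
|\psi*Y(T)-F_\psi*\Pi(T)|\le C_{\beta,\psi}\,b(T)^{1.1},\qquad T\in\mathbb T\cap[0,t].
\]
\end{proposition}

We first deduce the theorem. By \eqref{modes}, there is a constant $K_0\ge1$ such that
\begin{equation}\label{env}
b(t)=K_0N^{-1/2}\big(|g^N|e^{\lambda t}+(1+\Theta_N)e^{\lambda't}\big)
\end{equation}
satisfies $|F_\chi*\Pi|\le b/2$. With probability tending to $1$, there is $t_*\in(0,\log N)$ with $b(t_*)=\delta_1$. Let $t\le t_*\wedge\zeta$ be maximal such that $\max(|\chi*Y|,A)\le b$ on $[0,t]$. After decreasing $\delta_1$, the two propositions and the Lipschitz continuity of $\chi*Y$ give
\[
A(t)\le b(t)/2,\qquad|\chi*Y(t)|\le3b(t)/4,\qquad Y^*(t)<10^{-4}.
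\]
By continuity, $t=t_*$. So \eqref{Qb} and the conclusion of Proposition \ref{lin} hold on $[0,t_*]$. At a fixed time, which we may place in $\mathbb T$, we have $b^{1.1}=O_\pp(N^{-0.55})$. This proves part (a).

Using \eqref{modes} and interpolating between the points of $\mathbb T$, we obtain for all $t\le t_*$
\begin{equation}\label{main}
\Big|\psi*Y(t)-N^{-1/2}\sum_j\widehat\psi(z_j)g_j^Ne^{z_jt}\Big|\le C_{\beta,\psi}\big(N^{-1/2}\Theta_Ne^{\lambda't}+b(t)^{1.1}\big).
\end{equation}
If $\psi$ is a probability density supported in $(0,\rho)$, Lemma \ref{geo}(b) gives
\begin{equation}\label{moll}
|Y-\psi*Y|\le C\big(\sqrt{\rho A}+A+N^{-2}\big).
\end{equation}
In part (b), we have $b=O_\pp(\alpha_N)$ within bounded distance of $t_N$. There $A=O_\pp(\alpha_N^2)$, by \eqref{Qb} and $\alpha_N^{0.8}\ge N^{-0.03}$. Divide \eqref{main} and \eqref{moll} by $\alpha_N$, let $N\to\infty$, and then let $\rho\to0$. Since $\widehat\psi(z_j)\to1$, part (b) follows.

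It remains to prove the two propositions.

\subsection{The a priori estimate}

Define
\[
\mathcal E(t)=2[\sigma U\one_I]_t-2\av{\sigma U\one_I}_t,\qquad
\Omega(t)=\int_0^t(Y^*+A)^2\big((s+3)\wedge t\big)\dd s.
\]
Throughout this subsection $t\le\zeta$, and an omitted time argument is $t$.

\begin{lemma}\label{master}
There is an absolute $c_0>0$ such that $S+D+c_0A\le\mathcal E+CH+o(1)Q$. Moreover, $Q(t)\le C_\beta\iota$ for $t\le3$.
\end{lemma}

\begin{lemma}\label{two}
With the same $c_0$,
\[
\mathcal E\le\tfrac{c_0}2A+CH+CQ(t-1.5)+C\beta H(t-3.5)+C_\beta(\iota+\Omega+A^{3/2})+o(1)Q.
\]
\end{lemma}

\pf{Proof of Proposition \ref{apriori}.} Take $\chi$ supported in $(0,\rho)$. By \eqref{moll} and the hypotheses, $(Y^*+A)^2\le C(b^2+\rho A)$ on $[0,t]$. Hence $\Omega\le Cb^2+C\rho(A+\int_0^tA)$. Choose $\rho$ and $\delta_1$ small in terms of the constant $C_\beta$ of Lemma \ref{two}. The two lemmas then bound $S+D+c_0A/4$ by a non-decreasing function of time. Since $S\ge-\iota$, we may take suprema and absorb $o(1)Q$. For $s\le t$, this gives
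\[
Q(s)\le C\int_0^sQ+CQ(s-1.5)+C\beta\int_0^{(s-3.5)_+}Q+C_\beta\big(\iota+b(s)^2\big).
\]
Let $\gamma=\frac27\log\beta$, so that $\gamma\le1.2\lambda'$, and let $W(s)=\iota e^{\gamma s}+b(s)^2$. Then $W(s-r)\le e^{-\gamma r}W(s)$ for $r\ge0$, and $\beta e^{-3.5\gamma}=1$. Therefore
\[
\sup_{[0,t]}\frac QW\le C\big(\gamma^{-1}+e^{-1.5\gamma}\big)\sup_{[0,t]}\frac QW+C_\beta.
\]
For large $\beta$ we conclude that $Q\le C_\beta W$. Finally, $\iota e^{\gamma s}\le N^{-0.63}(\sqrt N\,b(s))^{1.2}=N^{-0.03}b(s)^{1.2}$. \ep

\pf{Proof of Lemma \ref{master}.} Every secondary collision increases the velocity of the particle towards its wall, and the speed is at least this velocity. Summing over excursions gives $S\le2[u]-D_{\rm s}$, that is,
\[
S+D\le2[\sigma U]+4[(u-\sigma U)_+].
\]
At a primary collision $\sigma V\le v$, so $(u-\sigma U)_+\le\eps\bar v+v\one_{\{v>2,\,|V|>2\}}$. By \eqref{dZ} and \eqref{fl1}, $\eps[\bar v]\le o(1)Q$. By \eqref{dZ} and \eqref{fl2}, both $[v\one_{\{v>2,\,|V|>2\}}]$ and $[\sigma U\one_{I^c}]$ are at most $Ce^{-c\beta}A+CH$. For the latter, note that the terms $\sigma Uv\dd s$ in $\sigma U\dd Z_{\sigma,v}$ cancel between the two sides.

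For $v\in I$ and $w=w_{\sigma,v}\le v$, we have
\[
\sigma U\dd Z_{\sigma,v}=\tr(w)(v-w)\dd s\le\big(vw-\tfrac12\varphi(w)\big)\dd s.
\]
By \eqref{incr}, $\sum_\sigma\int_0^tw_{\sigma,v}\dd s\le0$. Lemma \ref{geo}(a) now gives $\av{\sigma U\one_I}\le-c_0A$, and the first claim follows for large $\beta$.

For $\theta\in(0,1]$, \eqref{fl} applied to $\theta\sigma U\one_I$ gives $\mathcal E\le C\theta A+4\beta H/\theta$. With a small absolute $\theta$, we get $Q\le C\beta H\le C\beta(\iota+\int_0^tQ)$. Gronwall's lemma gives the second claim. \ep

For Lemma \ref{two}, we replace $\sigma U$ by a function of the label. For $v\in I$ and $Z_{\sigma,v}(0)<q\le Z_{\sigma,v}(t)$, let $G^*(\sigma,q,v)$ be the value of $\sigma U$ when $Z_{\sigma,v}$ reaches $q$. Set $G^*=0$ otherwise. Let $\ell=N^{-1/3-\eta}$, and call the intervals $J_k=(k\ell,(k+1)\ell]\cap[0,t]$ \emph{cells}.

\begin{lemma}\label{net}
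We have
\begin{equation}\label{osc}
\ell\sum_k\sup_{J_k}|U-U(k\ell)|^2\le N^{-0.9\eta}Q.
\end{equation}
There is a function $G(\sigma,q,v)$, specified by $O(N^{1/3+2\eta}\log N)$ parameters of polynomial range, such that $|G|\le2$, $G$ vanishes unless $v\in I$ and $Z_{\sigma,v}(0)<q\le Z_{\sigma,v}(t)$, and
\begin{equation}\label{GG}
\sup_{\sigma,\,v\in I}\int|G-G^*|^2\dd q\le o(1)Q.
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Choose $r_k\in J_k$ maximizing $|U(r_k)-U(k\ell)|$. Let $e_k$ be $U(r_k)-U(k\ell)$, rounded towards zero to a multiple of $N^{-2}$. A primary collision changes $U$ by $\eps j$, where
\[
j=\eps^{-1}\big(\tr((1-\eps)V+\eps\sigma v)-\tr V\big),\qquad|j|\le C\bar v,\qquad\Big|\sum_\sigma j\Big|\le C\bar v|U|.
\]
Indeed, for $|V|\le1$ the sum equals $-2V$ if $\eps v\le1$, and is at most $4|V|/\eps$ in absolute value otherwise. A secondary collision exchanging momentum $d$ changes $U$ by at most $\eps d$.

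Split $(k\ell,(k+1)\ell]$ into $\lceil N\rceil^2$ equal pieces. Let $a=e_kj$ on the pieces before the one containing $r_k$, let $a=|e_kj|$ on that piece, and let $a=0$ on the others. Then $\sum e_k^2\le\eps N([a]+4D)$. The bounds on $j$, together with \eqref{dZ} and \eqref{fl1}, give
\[
[a]\le C\Big(\ell\sum_ke_k^2+A+\beta H\Big).
\]
Since $\eps N\ell=O(N^{-\eta})$ and $H\le(1+\log N)Q$, this proves \eqref{osc}. It follows that $\ell\sum_k\sup_{J_k}U^2\le CQ$; an incomplete last cell is compared with its predecessor, or with $U(0)$.

Next, split time into intervals of length $\ell'=\ell/\lceil N^\eta\rceil$. Record, up to an error $\ell'$, the time $t$ and the extrema of $Y$ on the part of each interval in $[0,t]$. For all $v\in I$, these data determine $Z_{\sigma,v}$ at the ends of each cell up to $C\ell'$. They thus determine a possibly empty open interval $\widetilde J_{k,\sigma,v}\subseteq Z_{\sigma,v}(J_k)$ that misses length at most $C\ell'$. Call it \emph{long} if its length exceeds $N^{\eta/2}\ell$. Put $G=-2$ on the long intervals. On the others, let $G$ be $\sigma U(k\ell)$, rounded towards zero to a multiple of $1/N$. Put $G=0$ elsewhere.

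The missed labels contribute at most $C\ell'\sum_k\sup_{J_k}U^2\le CN^{-\eta}Q$ to \eqref{GG}. By \eqref{osc}, the intervals that are not long contribute at most $CN^{-0.4\eta}Q$. On a long interval, $G^*=-2$ except at labels reached while $\sigma V>-2$, and these have measure at most $(v+2)\ell$. The corresponding cell has $\int_{J_k}\varphi(w_{\sigma,v})\dd s\ge N^{\eta/2}\ell/2$. So the long intervals contribute at most $CN^{-\eta/2}A$. \ep

\pf{Proof of Lemma \ref{two}.} We view $G$ as a test function by setting $q=vs-1-\sigma Y$. Let $G_1=G\one_{\{q\le3\}}$ and $G_2=G\one_{\{q>3\}}$. Let $\theta\in(0,1]$ be a small absolute constant, fixed at the end. Note that $\av{G^2}\le CA+o(1)Q$.

Applying \eqref{fl} to $\beta(\sigma U\one_I-G)$ and using \eqref{GG}, we get
\begin{equation}\label{p0}
[\sigma U\one_I-G]\le\av{\sigma U\one_I-G}+2H+o(1)Q.
\end{equation}
The function $G_1$ vanishes after time $4.1$. So \eqref{fl} for $\theta G_1$, with the delay $1.7$, and the second claim of Lemma \ref{master} give
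\begin{equation}\label{p1}
[G_1]\le\av{G_1}+C\theta A+C_\beta\iota+o(1)Q.
\end{equation}
It remains to treat $G_2$. We may assume $t>3.9$, as $G_2=0$ otherwise.

\pf{Step 1: passing to the previous collision.} Let $\kappa=0.01$, and let $t_1$ be the first multiple of $\ell$ after $t-1.9$. Let $\mathcal C$ be the union of the cells in $[0,t_1]$ whose closures consist of times that are $\kappa$-calm in $[0,t]$. Put $\mathcal B=[0,t_1]\setminus\mathcal C$.

The closure of a cell of $\mathcal B$ contains an $s$ with $|Y(s')-Y(s)|>\kappa|s'-s|$ for some $s'$. Here $|s'-s|\le0.02$, because $|Y|\le10^{-4}$. If $|s'-s|\le\ell$, then $|U|$ exceeds $\kappa$ somewhere on this cell or a neighbor. Otherwise, by the triangle inequality, no point of the cell is $\kappa/3$-calm in $[0,t-1.5]$. By Lemma \ref{geo}(b),(c) and \eqref{osc},
\begin{equation}\label{bad}
|\mathcal B|\le CA(t-1.5)+o(1)Q.
\end{equation}

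Define the test function
\begin{gather*}
a=\one_{\mathcal C}(s)\one_{\{|V|\le\kappa\}}G_2(\sigma,q',v'),\\
v'=(1-\eps)v-(2-\eps)\sigma V,\qquad q'=v's+1+\sigma Y.
\end{gather*}
A particle that leaves the piston at a calm time with $v'>\kappa$ is not caught before it reaches the wall, and its next label is $q'$. Hence every non-zero term of $[a]$ appears in $[G_2]$.

Conversely, consider a non-zero term of $[G_2]$ that does not arise in this way. The piston collisions of the preceding excursion took place before $t-1.9$. There are three possibilities for that excursion.
\begin{enumerate}[(i)]
\item It has a primary collision in $\mathcal B$.
\item It has a primary collision in $\mathcal C$ with $v'\le\kappa$.
\item It has no primary collision. Then it starts at time $0$ towards the wall, and reaches the wall after time $3/1.01$. Its initial speed is therefore below $0.4$.
\end{enumerate}
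In the last two cases, its secondary collisions exchange momentum at least $1/2$. Consequently,
\[
[G_2]\le[a]+2[\one_{\mathcal B}]+4D(t-1.5).
\]
Estimate $[\one_{\mathcal B}\one_I]$ by \eqref{fl} with the delay, and $[\one_{\mathcal B}\one_{I^c}]$ by \eqref{fl2}, both at time $t_1$. Also apply \eqref{fl} with the delay at time $t_1$ to $\theta a$, which vanishes for $v>1.05$. With $\Lambda(x)=x+C\theta x^2$, \eqref{dZ} and \eqref{bad} give
\begin{equation}\label{p2}
[G_2]\le\av{\Lambda(a)}+CH+CQ(t-1.5)+C\theta^{-1}\beta H(t-3.5)+o(1)Q.
\end{equation}

\pf{Step 2: expansion of the mean.} Calm times lie outside the relevant shadows, and $v-\sigma V=(v'+\sigma V)/(1-\eps)$. Changing variables from $v$ to $v'$, we find
\[
\av{\Lambda(a)}=\sum_\sigma\int_{\mathcal C}\int_I\Lambda(G_2(\sigma,q',v'))\,(v'+\sigma V)\,\frac{p(v)}{(1-\eps)^2}\dd v'\dd s.
\]
On $\mathcal C$ we have $V=U$, and the weight equals
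\[
(v'+\sigma V)p(v')+2\sigma Uv'p'(v')+O\big(C_\beta(U^2+\eps)\big).
\]

For fixed $v'$, the map $s\mapsto q'$ is increasing on $\mathcal C$, with derivative $v'+\sigma V$. It satisfies $q'(0)<3$ and $q'(t_1)\ge Z_{\sigma,v'}(t)$. Across a component of $\mathcal B$ it increases by at most twice the length of the component, which either has a calm endpoint or is all of $[0,t_1]$. So $q'(\mathcal C)$ covers the support of $G_2$ up to measure $2|\mathcal B|$. The first term of the weight therefore contributes $\av{\Lambda(G_2)}$, up to an error $C|\mathcal B|$.

In the other terms we may replace $G$ by $G^*$ at a cost $o(1)Q$, by \eqref{GG} and the Cauchy--Schwarz inequality. We claim that, for each $s$ and each function $\phi$ of bounded variation supported in $I$,
\begin{equation}\label{dispersion}
\Big|\int_IG^*\phi\dd v'\Big|\le C\|\phi\|_{BV}(Y^*+A)(s^+),\qquad\int_I(G^*)^2\dd v'\le CA(s^+).
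\end{equation}
Here $G^*$ is evaluated at $(\sigma,q',v')$, and $s^+=(s+3)\wedge t$. Taking $\phi=v'p'(v')\one_I\one_{\{q'>3\}}$, we obtain
\begin{align*}
\av{\Lambda(a)}\le{}&\av{G_2}+C\theta A+C|\mathcal B|+o(1)Q\\
&+C_\beta\int_0^t|U(s)|\,(Y^*+A)(s^+)\dd s+C_\beta A^{3/2}.
\end{align*}
The integral term is at most $\theta A+C_\beta\Omega/\theta$. Together with \eqref{p0}--\eqref{p2}, this proves the lemma for small $\theta$.

\pf{Step 3: proof of \eqref{dispersion}.} For $r>s$, let
\[
\varrho(r)=\frac{2+\sigma Y(s)+\sigma Y(r)}{r-s},\qquad\varrho_*(r)=\min_{(s,r]}\varrho.
\]
The label $q'$ is reached at the first $r$ with $\varrho(r)\le v'$. For $v'\in I$, this $r$ lies in $[s+1.9,s+2.1]$ whenever it is at most $t$. On that interval $\varrho,\varrho_*\in(1/2,2)$, and the change of variables from $v'$ to $r$ has density $-\varrho_*'(r)$.

Now $\varrho_*(r)=\varrho(r)$ holds exactly when $r\notin\mathcal S_{\sigma,\varrho(r)}$. Almost everywhere on this set, $-\varrho_*'=(\varrho_*-\sigma V)/(r-s)$ and $\sigma V=w_{\sigma,2}$. Elsewhere, $\varrho_*'=0$ and $w_{\sigma,1/2}=1/2$. Hence
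\[
\Big|-\varrho_*'(r)-\frac{\varrho_*(r)}{r-s}\Big|\le C\big(|w_{\sigma,2}(r)|+|w_{\sigma,1/2}(r)|\big).
\]
By \eqref{dZ}, we may use the density $\varrho_*/(r-s)$ in both integrals, at a cost $CA(s^+)$ times $\|\phi\|_\infty$ or $1$, respectively. The second bound then follows from Lemma \ref{geo}(b). For the first, $\varrho_*$ is monotone, so $\phi(\varrho_*)\varrho_*/(r-s)$ has $BV$ norm at most $C\|\phi\|_{BV}$. Integrate by parts and use $|\int_0^rU|\le C(Y^*+A)(r)$. \ep

\subsection{The linearization}\leavevmode

\pf{Proof of Proposition \ref{lin}.} In this proof, implicit constants may depend on $\beta$ and $\psi$. By \eqref{Qb} and the exponential growth of $b$,
\begin{equation}\label{small}
Q+H+(Y^*)^2=O(b^{1.2})\quad\text{on }[0,t].
\end{equation}
Use a smooth partition of unity to write $F_\psi(T-\cdot)=\sum_{n\ge0}f_n$. Here $f_n$ is supported in $[T_n-2,T_n]$, with $T_n=T-(n-1)_+$, and $\|f_n\|_{C^3}=O(e^{\lambda n})$. Only terms with $T_n>0$ matter. Since $b(T_n)=O(e^{-\lambda'n}b(T))$ and $1.1\lambda'>\lambda$, the identity \eqref{inverse} reduces the proposition to
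\begin{equation}\label{weak}
\int_0^\infty Y\,\mathcal Lf\dd s+\int f\dd\Pi=O\big(b(T)^{1.1}\big).
\end{equation}
This is needed for $T\in\mathbb T\cap[0,t]$ and polynomially many deterministic functions $f$, supported in $[T-2,T]$, with $\|f\|_{C^3}\le1$.

Let $R=\lceil2\log(1/b(T))\rceil$, so that $e^{-R}\le b(T)^2$. Write $P(s)$ for a power $(R+T-s)^C$. Then
\begin{equation}\label{sumP}
\sum_{0\le n\le T}P(T-n)\,b(T-n)^{1.2}=O\big(b(T)^{1.1}\big).
\end{equation}
We call errors of this size \emph{negligible}.

\pf{Step 1: momentum balance.} Let $\varpi$ be a smooth cutoff with bounded derivatives, equal to $1$ on $[0,R]$ and to $0$ beyond $2R$. For $s\le T$ and $|y|\le1$, put
\begin{align*}
\Phi^+(s,y,v)&=2v\varpi(v)\sum_{k\ge1}f\Big(s+\frac{2k+y}v\Big),\\
\Phi^-(s,y,v)&=2v\varpi(v)f(s-y/v)+\Phi^+(s,-y,v),
\end{align*}
and set $\Phi^+=0$ for $v\le0$. A term of $\Phi^+$ vanishes unless $1/(T-s)\le v\le2R$ and $k\le R(T-s)+1$. So $\Phi^+$ is smooth, and its derivatives up to order $3$ are $O(P(s))$.

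Consider a particle at distance $1+y$ from its wall. Assign it the value $\sigma\Phi^-(s,y,v)/N$ if the primary collision of its current excursion is still to come. Otherwise, assign it $\sigma\Phi^+(s,y,v)/N$, where $v$ is its velocity towards the wall. This value is constant in free flight and at the wall. We record three facts about the sum over all particles.
\begin{itemize}
\item At time $0$, it equals $\int f\dd\Pi+O(e^{-R}+\iota)$, by Proposition \ref{flux}(c).
\item At time $T$, only particles with $0<y\le|Y(T)|$ contribute, each at most $2|Y(T)|/N$. The sum is $O(Y(T)^2+Q(T))$, again by Proposition \ref{flux}(c).
\item Secondary collisions change it by $O(\int_0^TP\dd D)$ in total.
\end{itemize}
Secondary collisions also contribute at most $D(T)$ to $\frac MN\int_0^Tf\dd V$. The latter is itself $O(N^{-1/3}(Y^*(T)+N^{-2}))$, by two integrations by parts. All these errors are negligible, by \eqref{small} and \eqref{sumP}. Adding the jumps of the sum to the weighted momentum transfers, we find that $\int f\dd\Pi+[\sigma\Psi(s,v,u,\sigma Y)]_T$ is negligible, where
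\[
\Psi(s,v,u,y)=2f(s)(v-u)-\Phi^-(s,y,v)+\Phi^+(s,y,v-2u).
\]
Since $\Psi$ is $O(P)$-Lipschitz in $u$, we may replace $u$ by $\sigma U$ at a further cost $O(\int_0^TP\dd D)$.

\pf{Step 2: replacing the flux by its mean.} Let $\Psi_0=\Psi(s,v,0,0)=2vf(s)(1-\varpi(v))$. By \eqref{fl}, $[\,|\Psi_0|\,]_T=O(e^{-R}+H(T))$. Moreover,
\[
\Psi(s,v,\sigma U,\sigma Y)-\Psi_0=O\big(P(s)(|U|+|Y|)\big).
\]
Restrict this difference to $(T-n-1,T-n]$, divide it by $P(T-n-1)$, and apply \eqref{fl1} at time $T-n$. By \eqref{small} and \eqref{sumP}, $[\sigma(\Psi-\Psi_0)]_T$ differs negligibly from $\av{\sigma(\Psi-\Psi_0)}_T$. In the same way, \eqref{dZ} allows us to replace $\mathrm dZ_{\sigma,v}$ by $v\dd s$.

The first-order Taylor expansion of $\Psi$ in $(u,y)$ has remainder $O(P(u^2+y^2)+y^2/v)$, which is negligible against $vp(v)\dd v\dd s$. Its coefficients are
\[
\Psi_u=-2f-2\partial_v\Phi^+,\qquad\Psi_y=2\varpi f'+2\partial_y\Phi^+,
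\]
with $\Phi^+$ evaluated at $(s,0,v)$. We are left with
\[
2\int_0^T\!\!\int_0^\infty(U\Psi_u+Y\Psi_y)\,vp(v)\dd v\dd s.
\]
Integrating by parts and using Lemma \ref{geo}(b), we replace $U\Psi_u$ by $-Y\partial_s\Psi_u$ at a cost $O(\int_0^TP(A+N^{-2})\dd s)$. Removing the cutoff $\varpi$ costs $O(e^{-R}\int_0^TP|Y|\dd s)$. Both errors are negligible. With $\Sigma=\sum_{k\ge1}f'(s+2k/v)$, the coefficient of $Y(s)$ becomes
\[
8\int_0^\infty\big(f'(s)+\Sigma+\partial_v(v\Sigma)\big)\,vp(v)\dd v=\mathcal Lf(s).
\]
This proves \eqref{weak} and completes the proof of Theorem \ref{thm1}. \ep

\section{Proof of Theorem \ref{thm2}}\label{sec4}

We use the envelope \eqref{env}. For fixed $d\in(0,\delta_1]$, let $t(d)$ solve $b(t(d))=d$. The variables $|g^N|$, $1/|g^N|$ and $\Theta_N$ are bounded in probability. Hence $t(d)\to\infty$ and $N^{-1/2}(1+\Theta_N)e^{\lambda't(d)}\to0$ in probability, and
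\begin{equation}\label{td}
\lambda t(d)=\log\frac{d\sqrt N}{K_0|g^N|}+o_\pp(1).
\end{equation}
By \eqref{Qb}, there is a constant $K_1$, independent of $d$, such that $Y^*(t(d))<K_1d$ with probability tending to $1$.

For a lower bound, we may assume that the support of $\chi$ was chosen so small that $|\widehat\chi(z_j)|\ge1/2$ for all $j$. The functions $e^{z_js}$ are linearly independent on $[-1,0]$, so
\[
\sup_{s\in[-1,0]}\Big|\sum_j\widehat\chi(z_j)g_j^Ne^{z_j(t+s)}\Big|\ge C_\beta^{-1}|g^N|e^{\lambda t}\qquad\text{for all }t.
\]
Since $|\chi*Y|\le Y^*$, the estimates \eqref{main} and \eqref{td} give
\[
Y^*(t(d))\ge\frac d{C_\beta K_0}-C_\beta d^{1.1}-o_\pp(1).
\]
Thus there is a constant $K_2$ such that, for all sufficiently small $d$, we have $Y^*(t(d))\ge d/K_2$ with probability tending to $1$. For all sufficiently small $\delta$, it follows that
\[
\pp\big(t(\delta/K_1)\le\tau_\delta\le t(K_2\delta)\big)\longrightarrow1.
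\]
Together with \eqref{td}, this proves the theorem. \ep

\end{document}
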